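\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\sS}{\mathsf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\rs}{\mathrm{rs}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
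\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spal}{Spal}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Stab}{Stab}

\title[A local mirror transform]{A local mirror transform for Hitchin systems and $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ and $G^\vee$ be Langlands dual groups over a local field with enough roots of unity. We construct an explicit isomorphism between spaces of orbital integrals on the inertia stacks of $[\g/G]$ and $[\g^\vee/G^\vee]$, and we determine exactly which test functions have a mirror. Tame and wild level structures for the Hitchin system of $G$ satisfy the criterion. Each therefore has a mirror test function, independent of the curve, and the stringy point counts agree on every anisotropic Hitchin fiber. The same transform gives an isometry between the spaces of elliptic characters of the $p$-adic groups $G$ and $G^\vee$, taken with their pure inner forms. The proof combines endoscopic transfer with a reciprocity law for transfer factors, which we obtain by computing the residues of a Brauer class.
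\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Hausel and Thaddeus \cite{HT} predicted that the Hitchin systems of Langlands dual groups have the same stringy invariants. For $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ this is a theorem of Groechenig--Wyss--Ziegler \cite{GWZ1}, with a second proof by Maulik--Shen \cite{MS}. Gukov and Witten \cite{GW1,GW2} expect the duality to extend to surface operators. In mathematical terms, a level structure for $G$ at a point of the curve should have a mirror for $G^\vee$ that does not depend on the rest of the curve.

It is not obvious what this mirror should be. Wang, Wen and Wen \cite{WWW} treat dual parabolic subgroups of $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$. They also show that the natural guess for nilpotent orbits fails: Springer dual special orbits do not give SYZ mirrors when Lusztig's canonical quotient is nontrivial. This leaves the general question.

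\begin{quote}
\emph{Which level structures have a mirror, and what local rule produces it?}
\end{quote}

We answer this question for point counts over finite fields, in all Lie types and in all depths. As usual in the theory of the trace formula, a level structure is recorded by its test function.

\subsection{Main results}

In this introduction $G$ is split and semisimple with Weyl group $W$, and $N=|W|^2$. Let $F$ be a nonarchimedean local field containing a primitive $N$-th root of unity. The dual group $G^\vee$ is also regarded as a group over $F$.

The Lie algebras $\g$ and $\g^\vee$ have the same adjoint quotient $\fc$. A point $a\in\fc^{\rs}(F)$ determines maximal tori $T_a\subset G$ and $T_a^\vee\subset G^\vee$ with dual cocharacter lattices.

A stringy count is a count of objects equipped with an automorphism. Accordingly, a \emph{test function} will be a family $f=(f_s)$, where $s$ runs over the conjugacy classes of $N$-torsion elements in the pure inner forms of $G$, and $f_s\in C_c^\infty(\g_s(F))$. Its $\kappa$-orbital integrals, normalized by the Kostant section of $\g$, form a function
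\[
\Phi_f(a,s,\kappa),\qquad a\in\fc^{\rs}(F),\quad s\in T_a[N](F),\quad \kappa\in T_a^\vee[N](F).
\]
Let $\cI(G)$ be the space of these functions. Call $\Phi$ \emph{balanced} if it does not change when $s$ is multiplied by an $N$-torsion point of the maximal split subtorus of $T_a$. Put
\[
(\sS\Phi)(a,\kappa,s)=\Phi(a,s,\kappa).
\]

\begin{mainthm}[Theorems \ref{thm:zero} and \ref{thm:p}]\label{A}
Assume that the characteristic of $F$ is zero or sufficiently large. For $\Phi\in\cI(G)$, the function $\sS\Phi$ belongs to $\cI(G^\vee)$ if and only if $\Phi$ is balanced. Thus $\sS$ is an isomorphism between the balanced subspaces of $\cI(G)$ and $\cI(G^\vee)$.
\end{mainthm}

In characteristic zero we prove this for every quasi-split reductive group and every residue characteristic.

By a \emph{level structure} we mean a parahoric subgroup $\bP$ together with a smooth symplectic $\bP$-variety $Y$ and a proper equivariant map from $Y$ to polar parts of Higgs fields (Definition \ref{def:level}). Examples are the parabolic structures of \cite{WWW}, all parahoric structures, and closed orbits of irregular polar parts.

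\begin{mainthm}[Theorem \ref{thm:global}]\label{B}
Let $k$ be a finite field of large characteristic with $|k|\equiv1\bmod N$. Every level structure for $G$ over $k(\!(t)\!)$ has a balanced test function, and hence a mirror test function for $G^\vee$.

Let $\Sigma/k$ be a curve with a theta characteristic, and impose level structures at finitely many points. Then the normalized stringy point count of every anisotropic Hitchin fiber for $G$ equals the corresponding count for $G^\vee$, formed with the mirror test functions at the marked points and with no level structure elsewhere.
\end{mainthm}

Since $\sS$ is local, it also has a consequence that involves no curve. For a $p$-adic field $F$, let $\Ell(G)$ be the direct sum, over the pure inner forms of $G$, of the spaces spanned by the restrictions of irreducible characters to the strongly regular elliptic elements. It carries the elliptic inner product.

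\begin{mainthm}[Theorem \ref{thm:ell}]\label{C}
Let $F/\mathbb Q_p$ be a finite extension containing $\mu_N$, with $p$ large relative to $G$ and to the ramification index of $F$. Then $\sS$ induces an isometry
\[
\Ell(G)\ \xrightarrow{\ \sim\ }\ \Ell(G^\vee).
\]
It identifies the subspaces spanned by characters of depth zero. It takes stable elements onto the elements supported where the $N$-primary torsion part is trivial.
\end{mainthm}

For example, the elliptic characters of $\mathrm{Sp}_{2n}(F)$ are identified with those of the two inner forms of $\mathrm{SO}_{2n+1}(F)$.

\begin{remark}
Theorem \ref{B} has three limitations. The mirror is a test function, and we do not show that it comes from a single geometric level structure. The global identity concerns point counts of anisotropic fibers, not Hodge numbers of the total space. The lower bound on the characteristic is not effective. In particular, the theorem does not contain the equalities of E-polynomials in \cite{WWW}.
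\end{remark}

\subsection{Idea of proof}

A pair $(s,\kappa)$ determines the root system
\[
\Psi=\{\alpha\mid\alpha(s)=1,\ \alpha^\vee(\kappa)=1\}.
\]
It defines an endoscopic group $H$ of the connected centralizer of $s$ in $G$. Its dual $H^\vee$ is an endoscopic group of the connected centralizer of $\kappa$ in $G^\vee$.

The theorems of Waldspurger, Ng\^o and Arthur on endoscopic transfer describe $\cI(G)$ in terms of stable orbital integrals on the groups $H$. Waldspurger's non-standard transfer identifies these with stable orbital integrals on $H^\vee$. We use these deep results as they stand.

Two difficulties remain. First, the Kostant section of $\g$ is not a Kostant section of $\g_s$, and $\g_s$ need not be quasi-split. So each side acquires a correction factor, which can oscillate near the root hyperplanes. We write this factor as the evaluation of a Brauer class and show that its residues are symmetric in $s$ and $\kappa$ (Theorem \ref{thm:rec}). Second, one has to prove that level structures are balanced. This follows from a Bia\l ynicki-Birula argument on affine Spaltenstein fibers, in which the dimensions of the attracting cells cancel the stringy weights.

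The idea of exchanging an automorphism $s$ with an endoscopic character $\kappa$ is due to Groechenig--Wyss--Ziegler \cite{GWZ2}, following \cite{HT}. They use it globally and without level structure to reprove geometric stabilization. Gratien and Pig\'e \cite{GP} extend their method to the weighted case. Proposition \ref{prop:unit} below is a local form of that unramified identity. The new point here is that the exchange acts on arbitrary test functions.

Our passage to positive characteristic follows the approach of Cluckers--Hales--Loeser \cite{CHL} and Gordon--Hales \cite{GH}. Theorem \ref{C} has two relatives. Niblo--Plymen--Wright \cite{NPW} compare the $K$-theory of Langlands dual extended affine Weyl groups. The elliptic Fourier transforms of \cite{CO,ACR} also exchange two commuting elements, but they act on unipotent representations of a single group and its inner forms.

\subsection{Plan of the paper}

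Section \ref{s2} defines $\cI(G)$ and states the results on endoscopy that we need. Section \ref{s3} proves the reciprocity law. Sections \ref{s4}, \ref{s5} and \ref{s6} prove Theorems \ref{A}, \ref{B} and \ref{C}.

\section{Stringy orbital integrals}\label{s2}

\subsection{Conventions}

Let $F$ have ring of integers $\cO$, uniformizer $t$, absolute Galois group $\Gamma$, and residue field $k$ of order $q$ and characteristic $p$.

Let $G$ be a pinned quasi-split connected reductive group with root datum $(X^*,R,X_*,R^\vee)$. Let $G^\vee$ be the pinned quasi-split $F$-group with the dual root datum. Write $\widetilde W\subset\operatorname{Aut}(X_*)$ for the group generated by $W$ and the Galois action. Fix a multiple $N$ of $|\widetilde W|$, and assume that $F$ contains a primitive $N$-th root of unity $\zeta$. We use $\zeta$ to identify $\mu_N(F)$ with $\Z/N$ and with $\mu_N(\C)$. If $F$ has positive characteristic, we assume that $G$ is split semisimple and that $p$ is large.

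Fix a positive definite $\widetilde W$-invariant integral form $B$ on $X_*$. It identifies the Cartan algebras $\ft$ and $\ft^\vee$, together with their root hyperplanes. Hence $\g$ and $\g^\vee$ have the same adjoint quotient $\fc$. The form extends to nondegenerate invariant forms on all the reductive Lie algebras below. Reductive groups and tori are given the Haar measures attached to these forms.

For $a\in\fc^{\rs}(F)$, let $X_a\in\g(F)$ be the value of the Kostant section and let $T_a$ be its centralizer. Define $T_a^\vee\subset G^\vee$ in the same way. The rational orbits above $a$, in all pure inner forms of $G$, are the twists $X_{a,x}$ of $X_a$ by the classes $x\in H^1(F,T_a)$.

An element $\kappa\in T_a^\vee[N](F)$ is a $\Gamma$-invariant homomorphism $X_*(T_a)\to\Z/N$. It gives a map $T_a[N]\to\mu_N$. Composing with the Kummer boundary, we get
\begin{equation}\label{eq:kummer}
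\kappa_*:H^1(F,T_a)\longrightarrow H^2(F,T_a[N])\longrightarrow\Br(F)[N].
\end{equation}
Set $\langle x,\kappa\rangle=\exp(2\pi i\inv_F\kappa_*x)$. This is the Tate--Nakayama pairing of $x$ with $\kappa$, viewed in the complex group $\widehat T_a^{\,\Gamma}$. The construction \eqref{eq:kummer} makes sense over any $F$-scheme.

For a subgroup $W'\subset\widetilde W$, the torsion of $(X_*)_{W'}$ is killed by $|W'|$. Therefore
\begin{equation}\label{eq:tors}
\text{every connected component of }(X^*\otimes\C^\times)^{W'}\text{ contains an $N$-torsion point.}
\end{equation}
In particular, every character of $H^1(F,T_a)$ has the form $\langle\cdot,\kappa\rangle$.

\subsection{Test functions}

A \emph{sector} is an isomorphism class of pairs consisting of a pure inner form of $G$ and a rational element $s$ of that form with $s^N=1$. There are finitely many sectors. Let $G_s$ be the full centralizer of $s$, which may be disconnected.

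A \emph{test function} is a family $f=(f_s)$ with one member $f_s\in C_c^\infty(\g_s(F))$ for each sector. Suppose that $X\in\g_s(F)$ is regular semisimple for $G$, with centralizer $T$. Put
\[
O_f(s,X)=|D_{\g_s}(X)|^{1/2}\int_{T(F)\backslash G_s(F)}f_s(\Ad(g^{-1})X)\,dg,
\]
where $D$ denotes the Weyl discriminant.

Let $\cZ$ be the set of triples $(a,s,\kappa)$ with $a\in\fc^{\rs}(F)$, $s\in T_a[N](F)$ and $\kappa\in T_a^\vee[N](F)$. The centralizer of $X_{a,x}$ is canonically $T_a$, so we can define
\[
\Phi_f(a,s,\kappa)=\sum_{x\in H^1(F,T_a)}\langle x,\kappa\rangle\,O_f(s,X_{a,x}).
\]

\begin{definition}
Let $\cI(G)$ be the space of the functions $\Phi_f$ on $\cZ$. A function $\Phi$ on $\cZ$ is \emph{balanced} if $\Phi(a,sz,\kappa)=\Phi(a,s,\kappa)$ for every $N$-torsion point $z$ of the maximal split subtorus of $T_a$. We put $(\sS\Phi)(a,\kappa,s)=\Phi(a,s,\kappa)$.
\end{definition}

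By Tate--Nakayama duality, $\Phi$ is balanced exactly when it depends on $s$ only through the character of $H^1(F,T_a^\vee)$ defined by $s$. Hence
\begin{equation}\label{eq:nec}
\sS\Phi\in\cI(G^\vee)\quad\Longrightarrow\quad\Phi\text{ is balanced.}
\end{equation}

\subsection{Results from endoscopy}

All orbital integrals include the factor $|D|^{1/2}$, and transfer factors omit $\Delta_{IV}$. For a quasi-split group $H$, let $\SI(H)$ be the space of stable orbital integrals of functions in $C_c^\infty(\h(F))$. Its elements are functions on the regular semisimple locus of the adjoint quotient, and we identify them with their restrictions to dense open subsets.

\smallskip
\noindent\textbf{(E)} \emph{Let $F$ have characteristic zero and let $G'$ be connected reductive. Let $\varphi$ be a function on the regular semisimple orbits in $\g'(F)$. If $\varphi$ is the orbital integral of a function in $C_c^\infty(\g'(F))$, then
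\[
b\longmapsto\sum_X\Delta(b,X)\varphi(X)
\]
belongs to $\SI(H)$ for every endoscopic datum $H$ of $G'$. Conversely, if this holds for all elliptic data, then $\varphi$ is such an orbital integral.}

\smallskip
The first assertion is endoscopic transfer \cite{W97,Ngo}. The second is the description of its image, due to Arthur \cite{Ar}; see \cite[I.4.11--4.12]{MW}. There the image is described as the space of families compatible with automorphisms of the data and with passage to Levi subgroups. The transfers of a single function $\varphi$ form such a family. One passes from groups to Lie algebras by the exponential map and a dilation.

\smallskip
\noindent\textbf{(NS)} \emph{Let $F$ have characteristic zero. Let $H$ and $H^\vee$ be dual quasi-split groups, with adjoint quotients identified by $B$. Then $\SI(H)=\SI(H^\vee)$.}

\smallskip
This is non-standard transfer \cite[\S1.8]{W08}, which is unconditional by \cite{Ngo}. It is stated there for simply connected groups. The general case follows because $\SI(H)$ depends only on the Lie algebra $\h$.

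\smallskip
\noindent\textbf{(FL)} \emph{Let $F=k(\!(t)\!)$ with $p$ large. Let $H$ be an unramified endoscopic group of an unramified group $G'$, and give the groups of $\cO$-points volume one. The $\kappa$-orbital integrals of $1_{\g'(\cO)}$, based at an integral Kostant section, equal the stable orbital integrals of $1_{\h(\cO)}$. These in turn equal the stable orbital integrals of $1_{\h^\vee(\cO)}$.}

\smallskip
These are the two fundamental lemmas of \cite[Th\'eor\`emes 1.11.1 and 1.12.7]{Ngo}.

\section{A reciprocity law for transfer factors}\label{s3}

\subsection{Types}

For $s\in X_*\otimes\mu_N$ and $\kappa\in X^*\otimes\mu_N$, put
\[
R_s=\{\alpha\in R\mid\alpha(s)=1\},\qquad R_\kappa=\{\alpha\in R\mid\alpha^\vee(\kappa)=1\},\qquad\Psi=R_s\cap R_\kappa .
\]
The stabilizer of $(s,\kappa)$ in $\widetilde W$ is $W(\Psi)\rtimes\Omega$, where $\Omega$ is the subgroup preserving the positive roots of $\Psi$.

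\begin{definition}
A \emph{type} is a triple $\mathfrak d=(s,\kappa,\rho)$, where $\rho:\Gamma\to\Omega$ is a continuous homomorphism that agrees modulo $W$ with the Galois action defining $G$.
\end{definition}

Let $H$ be the quasi-split group with root datum $(X^*,\Psi,X_*,\Psi^\vee)$ and Galois action $\rho$. Its adjoint quotient $\fc_H$ is an affine space over $F$. Let $U\subset\fc_H$ be the inverse image of $\fc^{\rs}$.

Over $U$, the elements $s$ and $\kappa$ define sections of $T_a$ and $T_a^\vee$. We obtain a map $U(F)\to\cZ$, and we write $\Phi_{\mathfrak d}$ for the pullback of a function $\Phi$. Every point of $\cZ$ arises from some type: the Galois action on $X_*(T_a)$ fixes $s$ and $\kappa$, and we take $\rho$ to be its projection to $\Omega$.

The triple $\mathfrak d^\vee=(\kappa,s,\rho)$ is a type for $G^\vee$. It has the same variety $U$, and its group is $H^\vee$.

Fix $b_0\in U(F)$, and let $G'$ be the identity component of the centralizer of $s$ at $b_0$. Its roots are $R_s$, and $(H,\kappa,\rho)$ is an endoscopic datum for $G'$.

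The tori over the points of $U$ are identified with one another up to $W(\Psi)$. The elements of $G$ that carry the torus at $b_0$ to the torus at $b$, compatibly with these identifications, form a torsor under a subgroup of $G'$. Inducing this torsor to $G'$ lifts the Kostant section of $\g$ to a morphism
\[
e:U\longrightarrow[\g'/G'].
\]
For $b\in U(F)$, the points of $[\g'/G'](F)$ above $b$ are the twists of $e(b)$ by $H^1(F,T_a)$. They correspond to the pairs $(s,X_{a,x})$.

\subsection{Transfer factors}

We need one transfer factor $\Delta(b,X)$ on all pure inner forms of $G'$, that is, for $X\in[\g'/G'](F)$ above $b$. If $G'$ is quasi-split with Kostant section $\epsilon$, put
\begin{equation}\label{eq:delta}
\Delta(b,X)=\langle\inv(\epsilon(b),X),\kappa\rangle .
\end{equation}
Here $\inv(\epsilon(b),X)\in H^1(F,T_a)$ is the class of the torsor of isomorphisms. This is a Langlands--Shelstad transfer factor by \cite[Theorem 5.1]{Ko99} and, for pure inner forms, \cite[\S2]{Kal}. Some conventions replace $\kappa$ by $\kappa^{-1}$, which does not affect what follows.

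In general we use the doubling construction of \cite[\S3.4]{LS}. Put
\[
G''=(G'\times G')/Z(G'),
\]
with the center embedded diagonally. The group $G'_{\mathrm{ad}}$ embeds diagonally in $G''$, so $G''$ has a quasi-split \emph{pure} inner form. Thus $[\g''/G'']$ has a Kostant section. The rule $(\lambda_1,\lambda_2)\mapsto\kappa(\lambda_1-\lambda_2)$ on cocharacters defines an endoscopic datum for $G''$. We apply \eqref{eq:delta} to this datum and to the point $(X,e(b_0))$, and call the result $\Delta(b,X)$.

This function has three properties.
\begin{enumerate}
\item[(i)] Twisting $X$ by $x\in H^1(F,T_a)$ multiplies $\Delta(b,X)$ by $\langle x,\kappa\rangle$.
\item[(ii)] On each pure inner form of $G'$, it is a nonzero multiple of the Langlands--Shelstad factor.
\item[(iii)] Let $z\in Z(\widehat{G'})^\Gamma$ be $N$-torsion. Replacing $\kappa$ by $\kappa z$ multiplies $\Delta(b,X)$ by a constant times $\langle\xi,z\rangle$, where $\xi\in H^1(F,G')$ is the pure inner form containing $X$.
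\end{enumerate}
Property (i) is immediate. Property (ii) holds because, up to a constant, Lie algebra transfer factors are multiplicative in products and unchanged by central isogenies. Property (iii) is the functoriality of Kottwitz's bijection
\begin{equation}\label{eq:kott}
H^1(F,G')\cong\pi_0\big(Z(\widehat{G'})^\Gamma\big)^*
\end{equation}
of \cite[Theorem 1.2]{Ko86}. We use (ii) and (iii) only in characteristic zero.

Normalize $\Delta$ by $\Delta(b_0,e(b_0))=1$, and put $c_{\mathfrak d}(b)=\Delta(b,e(b))$. By (i),
\begin{equation}\label{eq:c}
\sum_X\Delta(b,X)\,O_f(s,X)=c_{\mathfrak d}(b)\,(\Phi_f)_{\mathfrak d}(b),
\end{equation}
where $X$ runs over the points of $[\g'/G'](F)$ above $b$.

\subsection{Residues}

We define $c_{\mathfrak d^\vee}$ for $G^\vee$ in the same way, with the same base point $b_0$.

\begin{theorem}\label{thm:rec}
We have $c_{\mathfrak d}=c_{\mathfrak d^\vee}$ on $U(F)$.
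\end{theorem}

\begin{proof}
We write the proof in the notation of \eqref{eq:delta}. For $G''$ it is the same, because the second coordinate $e(b_0)$ is constant and the datum of $G''$ restricts to $\kappa$ on the first factor.

Let $T$ be the torus over $U$ and let $\mathcal T=\operatorname{Isom}(\epsilon,e)$, a $T$-torsor. Put
\[
\beta=\kappa_*\mathcal T\in\Br(U)[N].
\]
Then $c_{\mathfrak d}(b)=\exp\big(2\pi i\inv_F(\beta(b)-\beta(b_0))\big)$.

Every irreducible component $\mathsf D$ of $\fc_H\smallsetminus U$ is the image of a hyperplane $\alpha=0$. The decomposition group of this hyperplane acts on $\{\pm\alpha\}$. If $\alpha\notin\Psi$, then the cover $\ft\to\fc_H$ is \'etale at the generic point of $\mathsf D$. So this action defines a character $\chi_\alpha$, of order at most two, of the Galois group of the function field of $\mathsf D$. We claim that the residue of $\beta$ is
\begin{equation}\label{eq:res}
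\partial_{\mathsf D}\beta=\begin{cases}\chi_\alpha&\text{if }\alpha\notin R_s\cup R_\kappa,\\0&\text{otherwise.}\end{cases}
\end{equation}

The right-hand side is the same for $\mathfrak d$ and $\mathfrak d^\vee$. Granting the claim, $\beta-\beta^\vee$ is unramified on the affine space $\fc_H$. By purity and homotopy invariance of the $N$-torsion of the Brauer group, it comes from $\Br(F)$. This proves the theorem.

To prove \eqref{eq:res}, let $\Lambda$ be the completed local ring of $\fc_H$ at $\mathsf D$. Let $u$ be a uniformizer and $L$ the fraction field. The Kostant section gives an element $X\in\g(\Lambda)$ with regular reduction. The summand $\fm$ of $\g_\Lambda$ on which $\ad X$ is topologically nilpotent is the Lie algebra of a reductive subgroup $M\subset G_\Lambda$. This subgroup has roots $\pm\alpha$, and its generic fiber contains $T_L$.

\smallskip
\emph{Case I: $\alpha\in R_s$.} The element $s$ is central in $M_L$, so it extends over $\Lambda$. Hence $e$ extends to a $\Lambda$-point of $[\g'/G']$. This point is regular, because $X$ is regular in $\g$. The regular locus of $[\g'/G']$ is a gerbe under the regular centralizer $J'$ \cite[Proposition 2.2.1]{Ngo}. So $\mathcal T$ extends to a $J'$-torsor over $\Lambda$.

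If $\alpha\notin R_\kappa$, then $\alpha\notin\Psi$, and $T$ extends to a torus $T_\Lambda$. There is a homomorphism $J'\to T_\Lambda$ that is the identity on generic fibers \cite[Proposition 2.4.2]{Ngo}. Thus $\mathcal T$ extends to a $T_\Lambda$-torsor, and $\beta$ is unramified.

If $\alpha\in R_\kappa$, then $\kappa$ kills the coroots of $M$. It therefore defines a central extension of $M$ by $\mu_N$, which on $T_L$ is the extension used in \eqref{eq:kummer}. Restrict it to $J'\subset M$ and apply the boundary map to the extended torsor. This gives a class in $H^2(\Lambda,\mu_N)$ extending $\beta$.

\smallskip
\emph{Case II: $\alpha\notin R_s$.} Now $T$ extends to a torus $T_\Lambda$, and $\epsilon$ is regular semisimple for $G'$ over $\Lambda$.

Write $X=Z+X'$, with $Z$ central in $\fm$ and $X'\in[\fm,\fm]$. The reduction of $X'$ is a nonzero nilpotent element, so $[\fm,\fm]\cong\mathfrak{sl}_2$ over $\Lambda$. The function $\alpha$ is a uniformizer on an \'etale cover of $\Lambda$. So we can choose the isomorphism such that
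\[
X'=\begin{pmatrix}0&1\\du^2&0\end{pmatrix},\qquad d\in\Lambda^\times .
\]
The character $\chi_\alpha$ is that of the extension generated by $\sqrt d$. Put
\[
X_1=Z+u\begin{pmatrix}0&1\\d&0\end{pmatrix}.
\]

The element $X_1$ is conjugate to $X$ by $\operatorname{diag}(u,1)\in M_{\mathrm{ad}}(L)$. Hence $\inv(X,X_1)$ is the image under $\alpha^\vee$ of the class of $u$ in
\[
H^1(L,T_\alpha)=L^\times/\operatorname{Nm}L[\sqrt d]^\times ,
\]
where $T_\alpha$ is the norm one torus. Let $e_1$ be the twist of $e$ by this class.

The centralizer of $X_1$ extends to a maximal torus of $G_\Lambda$, and $s$ extends to a section of that torus. Therefore $e_1$ extends to a $\Lambda$-point of $[\g'/G']$. This point is regular semisimple, since every root in $R_s$ takes a unit value. So $\operatorname{Isom}(\epsilon,e_1)$ extends to a $T_\Lambda$-torsor and does not contribute to the residue.

It remains to apply $\kappa\circ\alpha^\vee$ to the class of $u$. The result is zero if $\alpha\in R_\kappa$ or if $d$ is a square. Otherwise Galois invariance forces $\alpha^\vee(\kappa)=-1$. The result is then the boundary of $u$ for the squaring map of $T_\alpha$, which is the quaternion algebra $(d,u)$. Its residue is $\chi_\alpha$. This proves \eqref{eq:res}.
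\end{proof}

\section{The mirror transform}\label{s4}

\subsection{Characteristic zero}

\begin{proposition}\label{prop:PW}
Let $F$ have characteristic zero. A function $\Phi$ on $\cZ$ belongs to $\cI(G)$ if and only if the following hold.
\begin{enumerate}
\item[(a)] $\Phi(a,s,\kappa)$ depends on $\kappa$ only through the character $\langle\cdot,\kappa\rangle$ of $H^1(F,T_a)$.
\item[(b)] $c_{\mathfrak d}\Phi_{\mathfrak d}\in\SI(H)$ for every type $\mathfrak d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi=\Phi_f$. Condition (a) is clear. On a pure inner form of $\g'$, the function $O_f(s,\cdot)$ is the orbital integral, for the connected centralizer, of a finite sum of conjugates of $f_s$. So (b) follows from \eqref{eq:c}, (ii) and (E).

Conversely, assume (a) and (b). By (a), \eqref{eq:tors} and Fourier inversion, there is a unique function $O$ on isomorphism classes of pairs $(s,X)$ such that
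\[
\Phi(a,s,\kappa)=\sum_x\langle x,\kappa\rangle\,O(s,X_{a,x}).
\]
Formula \eqref{eq:c} holds for $O$ and $\Phi$. Fix a sector $s$, and regard $\varphi=O(s,\cdot)$ as a function on the $G$-regular semisimple elements of $\g_s(F)$.

Let $X$ be regular semisimple in $\g_s$. Near $X$, Fourier inversion expresses $\varphi$ through transfer factors and the functions in (b). These are locally constant at $X$. So $\varphi$ extends by continuity to all regular semisimple elements of $\g_s(F)$.

Consider an elliptic endoscopic datum for $G_s^\circ$. We may take its semisimple element to be Galois invariant. By ellipticity and \eqref{eq:tors}, we may multiply that element by a central one to make it $N$-torsion. The datum then comes from a type $\mathfrak d=(s,\kappa,\rho)$, and $G_s^\circ$ is a pure inner form $\xi$ of the associated group $G'$.

Let $z$ run over $N$-torsion representatives of $\pi_0(Z(\widehat{G'})^\Gamma)$; they exist by \eqref{eq:tors}. The types $\mathfrak d_z=(s,\kappa z,\rho)$ have the same $H$, $U$ and $G'$. By (iii) and \eqref{eq:kott}, the part of the sum \eqref{eq:c} belonging to $\xi$ is a linear combination of the functions $c_{\mathfrak d_z}\Phi_{\mathfrak d_z}$, with constant coefficients. By (b), it lies in $\SI(H)$.

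Now (E) gives $f_s\in C_c^\infty(\g_s(F))$ whose $G_s^\circ(F)$-orbital integral is $\varphi$. Since $\varphi$ is $G_s(F)$-invariant, the $G_s(F)$-orbital integral of $f_s$ is $[G_s(F):G_s^\circ(F)]\,\varphi$. Dividing by this index in each sector gives a test function $f$ with $\Phi_f=\Phi$.
\end{proof}

\begin{theorem}\label{thm:zero}
Let $F$ have characteristic zero, and let $\Phi\in\cI(G)$. Then $\sS\Phi\in\cI(G^\vee)$ if and only if $\Phi$ is balanced.
\end{theorem}

\begin{proof}
Condition (a) for $\sS\Phi$ says that $\Phi$ is balanced. By Theorem \ref{thm:rec},
\[
c_{\mathfrak d^\vee}(\sS\Phi)_{\mathfrak d^\vee}=c_{\mathfrak d}\Phi_{\mathfrak d}.
\]
This function lies in $\SI(H)$, which equals $\SI(H^\vee)$ by (NS). So condition (b) for $\sS\Phi$ always holds.
\end{proof}

Condition (a) for $\Phi$ says that $\sS\Phi$ is balanced. Applying the theorem to $G^\vee$ as well, we see that $\sS$ is an isomorphism between the balanced subspaces.

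\begin{example}
Let $G=\mathrm{PGL}_2$, and let $s$ be the element of order two in an anisotropic torus $T$. Then $\g_s$ is the Lie algebra of $T$, and the orbital integrals in this sector are the even, locally constant, compactly supported functions on it. Under $\sS$ they become unstable orbital integrals on $\mathfrak{sl}_2$. So a twisted sector with no singular orbits is mirror to a cancellation between singular orbital integrals.
\end{example}

\subsection{Positive characteristic}

We use the Denef--Pas language and the constructible functions of \cite{CL}. The following form of the transfer principle is convenient.

\begin{lemma}\label{lem:transfer}
Consider a sentence of the Denef--Pas language in which we also allow atomic formulas $Q(h_1,\dots,h_m)=0$. Here the $h_i$ are constructible functions and $Q$ is a complex polynomial. For large $p$, the truth of the sentence in a local field depends only on the residue field.
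\end{lemma}

\begin{proof}
By Pas's elimination of valued field quantifiers \cite{Pas}, each $h_i$ is, for large $p$, a definable map to some $k^n\times\Z^{n'}$ followed by a function that depends only on $k$. To eliminate a valued field quantifier from the sentence, introduce new residue field and integer variables for the values of these maps. The new atomic formulas then involve only these variables, and Pas's theorem applies to the rest. After finitely many steps we reach a statement about $k$ and $\Z$ alone.
\end{proof}

\begin{theorem}\label{thm:p}
Let $G$ be split semisimple. Theorem \ref{thm:zero} holds for $F=k(\!(t)\!)$ when $p$ is larger than a bound depending only on $G$, $B$ and $N$.
\end{theorem}

\begin{proof}
Put $\mathcal A=\cI(G)$ and $\mathcal B=\sS^{-1}\cI(G^\vee)$. Let $\Pi$ be the operator that averages $s$ over the $N$-torsion of the maximal split subtorus of $T_a$. By \eqref{eq:nec}, we have $\mathcal B\subset\ker(1-\Pi)$. We must show that $\mathcal A\cap\ker(1-\Pi)\subset\mathcal B$.

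These spaces are modules over the locally constant functions on $\fc(F)$, and their elements are supported above compact sets. So the inclusion can be checked on the stalks at the points $c\in\fc(F)$. When the stalks have finite dimension, it is equivalent to
\begin{equation}\label{eq:rank}
\dim(\mathcal A+\mathcal B)_c=\dim\big((1-\Pi)\mathcal A\big)_c+\dim\mathcal B_c\qquad\text{for all }c .
\end{equation}

In characteristic zero, \eqref{eq:rank} holds by Theorem \ref{thm:zero}. Moreover, the Shalika germ expansion bounds $\dim\mathcal A_c$ by the number of rational orbits of pairs $(s,X)$ above $c$. For large $p$, this number is bounded independently of $F$ and $c$. Indeed, the number of geometric orbits is bounded, and so are the dimensions and component groups of their stabilizers. The same applies to $\mathcal B_c$. Let $C$ be a common bound.

It suffices to show that \eqref{eq:rank}, together with the bounds $\dim\mathcal A_c,\dim\mathcal B_c\le C$, is a sentence as in Lemma \ref{lem:transfer}. We can then compare $F$ with the unramified extension of $\mathbb Q_p$ that has residue field $k$.

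For large $p$, all sectors, all maximal tori and all torsors under these tori are split by one tame Galois extension of bounded degree. Take this extension as a parameter, as in \cite{CHL} and \cite[\S2]{GH}. Then $\cZ$, the sectors, the elements $X_{a,x}$ and the classes $\kappa_*x$ are described by cocycles and are definable. The isomorphism $\Br(F)[N]\cong\Z/N$ is not definable. However, changing it amounts to changing $\zeta$, so we may quantify over all generators of $\Br(F)[N]$.

Test functions are spanned by the characteristic functions of balls in the spaces $\g_s(F)$, and these form a definable family. Their orbital integrals are integrals of the algebraic Liouville volume form on the orbit, whose absolute value is the measure used to define $O_f$. So they are constructible functions of the ball and of $(s,X)$, by \cite{CL,CGH}. Thus each of the three spaces in \eqref{eq:rank} is spanned by a definable family $(\Phi_y)$ whose values are given by finitely many linear combinations of constructible functions.

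Finally, the stalk at $c$ of the span of $(\Phi_y)$ has dimension at least $m$ exactly when the following holds. There are $y_1,\dots,y_m$ such that, for every $n$, there are $z_1,\dots,z_m\in\cZ$ above the ball of radius $q^{-n}$ around $c$ with $\det(\Phi_{y_i}(z_j))\ne0$. This is a formula of the allowed kind, and only $m\le2C+1$ is needed.
\end{proof}

\section{Topological mirror symmetry for arbitrary level structures}\label{s5}

In this section $G$ is split semisimple, $p$ is large, and $q\equiv1\bmod N$.

\subsection{Affine Spaltenstein fibers}

Let $F=k(\!(t)\!)$. For a parahoric subgroup $\bP$ with Lie algebra $\fp$, let $\fp^\sharp$ be the dual lattice of $\fp$ with respect to $B$. Then $t\fp^\sharp\subset\fp\subset\fp^\sharp$, and $B$ induces a nondegenerate invariant form on $\fp^\sharp/\fp$. We regard $\bP$ as a pro-algebraic group over $k$.

\begin{definition}\label{def:level}
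A \emph{level structure} is a triple $(\bP,Y,\mu)$, where:
\begin{itemize}
\item $\bP$ is a parahoric subgroup of $G(F)$;
\item $Y$ is a smooth symplectic $k$-variety, on which a finite type quotient of $\bP$ acts preserving the symplectic form;
\item $\mu:Y\to t^{-n}\fp^\sharp/\fp^\sharp$ is a proper equivariant morphism, for some $n$.
\end{itemize}
\end{definition}

In the examples $\mu$ is the moment map. A point $Y$ gives parahoric Higgs bundles. The choice $\bP=G(\cO)$ and $Y=T^*(G/P)$ gives the parabolic Higgs bundles of \cite{WWW}. A closed coadjoint orbit in $t^{-n}\fp^\sharp/\fp^\sharp$ prescribes an irregular polar part.

For a regular semisimple $X\in\g(F)$ with centralizer $T$, put
\[
\Spal_X=\{(g,y)\in G(F)\times^{\bP}Y(k)\mid\Ad(g^{-1})X\equiv\mu(y)\bmod\fp^\sharp\}.
\]
Suppose that $s\in T[N](F)$ fixes $m=(g,y)$. Then $s'=g^{-1}sg$ lies in $\bP$ and fixes $y$. Put
\[
\delta(m,s)=\dim(\fp^\sharp/\fp)^{s'}+\dim_yY^{s'},
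\]
and define
\begin{equation}\label{eq:spal}
O(s,X)=|D_{\g_s}(X)|^{1/2}\sum_{m\in T(F)\backslash\Spal_X^s}\frac{q^{-\delta(m,s)/2}}{\vol\Stab_{T(F)}(m)} .
\end{equation}
On the nontrivial pure inner forms of $G$ we put $O=0$.

This is the orbital integral of a test function, which we call the test function of the level structure. Indeed, $G_s(F)$ has finitely many orbits on $(G(F)/\bP)^s$. We take $f_s(X)$ to be the sum, over representatives $g$ of these orbits, of
\[
\vol(G_s(F)\cap g\bP g^{-1})^{-1}\sum_{y:\,(g,y)\in\Spal_X^s}q^{-\delta/2}.
\]

\begin{proposition}\label{prop:bal}
The test function of a level structure is balanced.
\end{proposition}

\begin{proof}
Let $A$ be the maximal split subtorus of $T$, and let $M$ be its centralizer. Choose a generic cocharacter $\lambda$ of $A$. Let $V$ be the unipotent subgroup on whose Lie algebra $\fu$ the weights of $\lambda$ are positive.

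By the Iwasawa decomposition, $G(F)/\bP$ is the disjoint union of the orbits $V(F)g\bP$, where $g\bP$ runs over the cosets whose facet lies in the building of $M$. This decomposition is $T(F)$-equivariant. So the $s$-fixed points lie in orbits for which $g\bP$ is $s$-fixed.

Fix such an orbit and conjugate so that $g=1$. Since $V(F)\cap\bP$ is a pro-$p$ group, the $s$-fixed part of the orbit is $V_s(F)/(V_s(F)\cap\bP)$. The map $v\mapsto\Ad(v^{-1})X-X$ is a bijection from $V_s(F)$ to $\fu_s(F)$. Its Jacobian is
\[
j=|D_{\g_s}(X)/D_{\fm_s}(X)|^{1/2}.
\]
Therefore the weighted number of points of $\Spal_X^s$ above this orbit is
\begin{equation}\label{eq:cell}
j^{-1}\,[\fu_s\cap\fp^\sharp:\fu_s\cap\fp]\sum_{\substack{y\in Y^s(k)\\ \mu(y)\in X+\fu(F)}}q^{-\delta/2},
\end{equation}
where the condition on $\mu(y)$ is taken modulo $\fp^\sharp$.

The torus $A$ acts on $\fp^\sharp/\fp$ and on $Y$ through its constant loops. The representation $(\fp^\sharp/\fp)^s$ is self-dual. So the index in \eqref{eq:cell} is $q^{i}$, where
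\[
2i=\dim(\fp^\sharp/\fp)^s-\dim(\fp^\sharp/\fp)^{s,A}.
\]

If $\mu(y)\in X+\fu(F)$, then $\lambda(z)\mu(y)$ tends to $X$ as $z\to0$. Since $\mu$ is proper, $\lambda(z)y$ has a limit $y_0\in Y^{s,A}$ with $\mu(y_0)=X$. Conversely, every point of $Y^s$ attracted to such a $y_0$ occurs in the sum. By the Bia\l ynicki-Birula theorem, these points form an affine space. Since $Y^s$ is symplectic, its dimension $i'$ satisfies
\[
2i'=\dim_{y_0}Y^s-\dim_{y_0}Y^{s,A}.
\]

Thus $\delta-2i-2i'$ equals
\[
\delta_A=\dim(\fp^\sharp/\fp)^{s,A}+\dim_{y_0}Y^{s,A}.
\]
Summing over the orbits, we obtain
\[
O(s,X)=|D_{\fm_s}(X)|^{1/2}\sum_{m_0}\frac{q^{-\delta_A/2}}{\vol\Stab_{T(F)}(m_0)} .
\]
Here $m_0=(g,y_0)$ runs over the points of $\Spal_X$ fixed by $s$ and by $A$, modulo $T(F)$. The right-hand side depends only on the group generated by $s$ and $A$. Hence $O(sz,X)=O(s,X)$ for $z\in A[N]$.
\end{proof}

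\subsection{Unmarked points}

Let $\mathbf 1_G\in\cI(G)$ be the function attached to the trivial level structure, in which $\bP=G(\cO)$, $Y$ is a point and $\mu=0$.

\begin{proposition}\label{prop:unit}
We have $\sS\mathbf 1_G=\mathbf 1_{G^\vee}$.
\end{proposition}

\begin{proof}
Fix a type $\mathfrak d=(s,\kappa,\rho)$. Here $\delta=0$, and $\Spal_X^s$ is the set of extensions over $\cO$ of the $G$-torsor together with $s$ and $X$. Let $\bar\rho$ be the $\pi_0(G_s)$-torsor induced by $\rho$. If $\bar\rho$ is ramified, there are no extensions. Otherwise $\bar\rho$ extends uniquely. When nonempty, $\Spal_X^s$ is then an affine Springer fiber of an unramified form $G'$ of $G_s^\circ$.

Suppose first that $\rho$ is unramified. Since $q>|R|$, we can choose $b_0\in U(\cO)$. Then the group $G'$ of Section \ref{s3} is reductive over $\cO$. Let $\epsilon$ be an integral Kostant section. By Lang's theorem $\inv(\epsilon(b_0),e(b_0))$ is trivial, so \eqref{eq:delta} is already normalized. By \eqref{eq:c} and (FL), both $c_{\mathfrak d}(\mathbf 1_G)_{\mathfrak d}$ and $c_{\mathfrak d^\vee}(\mathbf 1_{G^\vee})_{\mathfrak d^\vee}$ equal the stable orbital integral of $1_{\h(\cO)}$. We conclude by Theorem \ref{thm:rec}.

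Suppose now that $\rho$ is ramified. We show that $(\mathbf 1_G)_{\mathfrak d}=0$; the same proof applies to $G^\vee$. We may assume that $\bar\rho$ is unramified. We follow \cite[Proposition 7.5]{Ko86}.

Lift the image of $\kappa$ in the adjoint group of $\widehat{G'}$ to an element $\tilde\kappa$ of the simply connected cover. Then $\sigma\mapsto\rho(\sigma)\tilde\kappa/\tilde\kappa$ is a cocycle with values in the center of that cover. It is nontrivial on inertia, because the stabilizer of $\tilde\kappa$ in $W(R_s)$ is $W(\Psi)$ by Steinberg's theorem. By Tate duality, it pairs nontrivially with some unramified class in $H^1(F,Z(G'_{\mathrm{sc}}))$. That class is the boundary of an element $g\in G'_{\mathrm{ad}}(\cO)$. Conjugation by $g$ preserves $1_{\g'(\cO)}$ and multiplies its $\kappa$-orbital integral by a scalar different from $1$. So the integral vanishes.
\end{proof}

\subsection{Hitchin fibers}

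Let $\Sigma/k$ be a smooth projective geometrically connected curve of genus $g$, with function field $K$. Let $S\subset\Sigma(k)$ be finite. Assume that $\Sigma$ has a theta characteristic over $k$. Then there is a rational $1$-form $\omega$ whose order $n_v$ is even at every place $v$ and zero on $S$. We use $\omega$ to trivialize the canonical bundle generically and near $S$.

Fix a level structure $(\bP_v,Y_v,\mu_v)$ at each $v\in S$, and take the trivial one elsewhere. Let $\mathcal M$ be the stack of triples $(E,\theta,(y_v))$, where:
\begin{itemize}
\item $E$ is a torsor under the parahoric group scheme defined by the $\bP_v$;
\item $\theta$ is a Higgs field on $E$ over $\Sigma\smallsetminus S$;
\item $y_v$ is a point of the twist of $Y_v$ by $E$, and $\mu_v(y_v)$ is the polar part of $\theta$ at $v$.
\end{itemize}

Let $a\in\fc^{\rs}(K)$ be \emph{anisotropic}, meaning that $T_a$ is anisotropic over $K\bar k$. Let $\mathcal M_a$ be the corresponding Hitchin fiber. Every automorphism $s$ of a point $m\in\mathcal M_a(k)$ is a torsion point of $T_a$, and hence is killed by $|W|$. The virtual dimension of the inertia stack of $\mathcal M$ at $(m,s)$ is
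\[
d(m,s)=-2\chi(\Sigma,\ad(E)^s)+\sum_{v\in S}\dim_{y_v}Y_v^s .
\]
The \emph{normalized stringy point count} is the sum over isomorphism classes of pairs
\[
\#_{\mathrm{st}}\mathcal M_a=\sum_{(m,s)}\frac{q^{-d(m,s)/2}}{|\operatorname{Aut}(m,s)|}.
\]
On a smooth symplectic orbifold, the age of an automorphism is half the codimension of its fixed locus. In that case this is the usual stringy count divided by $q^{\dim\mathcal M/2}$.

We now extend the definition to arbitrary test functions $f_v$ for $v\in S$. At the other places let $f_v$ come from the trivial level structure. Write $\prod^*_vu_v=L(1)\prod_vu_v/L_v(1)$, where $L$ is the Artin $L$-function of $X^*(T_a)$. Let $\tau$ denote the Tamagawa number. Put
\begin{equation}\label{eq:Z}
Z_G(a,f)=\tau(T_a)\sum_{s\in T_a[N](K)}\ \sum_{x\in H^1(K,T_a)}\ {\prod_v}^*\,O_{f_v}(s,t_v^{n_v}X_{a,x}).
\end{equation}
At almost every $v$, the local factor is $L_v(1)$ if $x$ is trivial at $v$ and zero otherwise. So the sums and products are finite.

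\begin{lemma}\label{lem:count}
If the $f_v$ are the test functions of the level structures, then $Z_G(a,f)=\#_{\mathrm{st}}\mathcal M_a$.
\end{lemma}

\begin{proof}
The generic fiber of a pair $(m,s)$ is one of the pairs $(X_{a,x},s)$. By gluing along formal discs, the pairs with a given generic fiber form the quotient groupoid of the restricted product
\[
{\prod_v}'\Spal^s_{t_v^{n_v}X_{a,x}}
\]
by $T_a(K)$. The form $B$ embeds $\ad(E)^s$ in its dual, with cokernel of length $\sum_v\dim(\fp_v^\sharp/\fp_v)^s$. Riemann--Roch therefore gives
\[
d(m,s)=(2g-2)\dim G_s+\sum_v\delta_v .
\]

Let $r$ be the rank of $G$. Give $T_a(\mathbb A_K)$ the product of our local measures, each multiplied by $L_v(1)$. Then $T_a(K)\backslash T_a(\mathbb A_K)$ has volume $q^{r(g-1)}L(1)\tau(T_a)$. By the product formula,
\[
\prod_v|D_{\g_s}(t_v^{n_v}X_{a,x})|_v^{-1/2}=q^{(g-1)(\dim G_s-r)}.
\]
By \eqref{eq:spal}, the weighted cardinality of the groupoid is thus the $(s,x)$-term of \eqref{eq:Z} multiplied by
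\[
q^{-(g-1)\dim G_s}\cdot q^{r(g-1)}\cdot q^{(g-1)(\dim G_s-r)}=1. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:global}
For $v\in S$, let $f_v$ be a balanced test function for $G$. Then there is a test function $f_v^\vee$ for $G^\vee$ with $\Phi_{f_v^\vee}=\sS\Phi_{f_v}$, and
\[
Z_G(a,f)=Z_{G^\vee}(a,f^\vee)
\]
for every anisotropic $a$. In particular, for arbitrary level structures,
\[
\#_{\mathrm{st}}\mathcal M_a=Z_{G^\vee}(a,f^\vee).
\]
\end{theorem}

\begin{proof}
The functions $f_v^\vee$ exist by Theorem \ref{thm:p}.

Since $T_a$ is anisotropic, \eqref{eq:tors} identifies the Galois invariants of its complex dual torus with the finite group $\mathfrak K=T_a^\vee[N](K)$. Global Tate--Nakayama duality gives an exact sequence
\[
0\to\ker^1(K,T_a)\to H^1(K,T_a)\to\bigoplus_vH^1(K_v,T_a)\to\mathfrak K^* .
\]
Ono's formula \cite{Ono,Oe} states that $\tau(T_a)=|\mathfrak K|/|\ker^1(K,T_a)|$.

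Since $n_v$ is even, $t_v^{n_v}X_a$ is $G(K_v)$-conjugate to the Kostant element above $t_v^{n_v}a$. Fourier inversion on $\mathfrak K$ now turns \eqref{eq:Z} into
\[
Z_G(a,f)=\sum_{s\in T_a[N](K)}\ \sum_{\kappa\in T_a^\vee[N](K)}\ {\prod_v}^*\,\Phi_{f_v}(t_v^{n_v}a,s,\kappa).
\]
The same formula holds for $G^\vee$. The tori $T_a$ and $T_a^\vee$ are isogenous, so they have the same $L$-factors. The two sums agree term by term, by the choice of $f_v^\vee$ for $v\in S$ and by Proposition \ref{prop:unit} for $v\notin S$.

The last assertion follows from Proposition \ref{prop:bal} and Lemma \ref{lem:count}.
\end{proof}

\section{Mirror symmetry for elliptic characters}\label{s6}

Let $G$ be split semisimple and let $N=|W|^2$. Choose $B$ so that every prime factor of its determinant divides $|W|$. For instance, give the short coroots square length two and then multiply by $|Z(G_{\mathrm{sc}})|^2$.

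Let $F/\mathbb Q_p$ be finite, with $q\equiv1\bmod N$. We take $p$ large relative to $G$ and to the ramification index of $F$. Then, in each group below, the exponential map identifies topologically nilpotent elements with topologically unipotent ones, compatibly with the Moy--Prasad filtrations, and the hypotheses of \cite{DB} hold.

\subsection{Descent}

By the topological Jordan decomposition, a compact element of a pure inner form of $G$ is uniquely a commuting product
\[
\gamma=r\,s\exp X .
\]
Here $X$ is topologically nilpotent, the order of $s$ divides a power of $N$, and $r$ has finite order prime to $pN$.

If $\gamma$ lies in an anisotropic maximal torus $T$, then $s^N=1$. Indeed, $T[N](F)$ is killed by $|W|$, because $\mu_N\subset F$ and $X_*(T)^\Gamma=0$. So for each prime $\ell$ dividing $|W|$, the group $T(F)$ has no element of order $\ell^{\,v_\ell(|W|)+1}$.

Every prime dividing $|\pi_1(G)|$ divides $N$, so the centralizer of $r$ is connected. The geometric conjugacy class of $r$ has a representative in $G(\cO)$, and the centralizer $G_r$ of this representative is unramified. The rational classes in that geometric class, in all pure inner forms of $G$, correspond to the pure inner forms of $G_r$.

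The isogeny of Cartan tori defined by $B$ is bijective on torsion prime to $N$. It therefore matches the classes $r$ for $G$ with the classes $r^\vee$ for $G^\vee$, and $\alpha(r)=1$ if and only if $\alpha^\vee(r^\vee)=1$. Thus $G_r$ and $G^\vee_{r^\vee}$ are dual quasi-split groups. Their group $\widetilde W$ is contained in $W$. Fix pinnings of them, so that Theorem \ref{thm:zero} applies.

Let $\cI^{\mathrm{ell}}(G_r)\subset\cI(G_r)$ be the subspace of functions that vanish unless $a$ is topologically nilpotent and $T_a$ is anisotropic. For $\Theta\in\Ell(G)$, define
\begin{equation}\label{eq:theta}
\Theta_r(a,s,\kappa)=\frac1{\vol T_a(F)}\sum_{x\in H^1(F,T_a)}\langle x,\kappa\rangle\,|D_G(\gamma_x)|^{1/2}\,\Theta(\gamma_x),
\end{equation}
where $\gamma_x=rs\exp X_{a,x}$.

\begin{lemma}\label{lem:descent}
The map $\Theta\mapsto(\Theta_r)$ is an isomorphism $\Ell(G)\cong\bigoplus_r\cI^{\mathrm{ell}}(G_r)$.
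\end{lemma}

\begin{proof}
Call a function on a pure inner form \emph{cuspidal} if its regular nonelliptic orbital integrals vanish. By Kazhdan \cite{Kaz}, $\Ell(G)$ consists exactly of the functions $\gamma\mapsto\int f(g^{-1}\gamma g)\,dg$ with $f$ cuspidal. We may take $f$ supported on the open and closed set of compact elements.

This set is the disjoint union, over the classes of $rs$, of the open subsets
\[
G(F)\times^{G_{rs}(F)}rs\exp\big(\g_{rs}(F)^{\mathrm{tn}}\big),
\]
where $\mathrm{tn}$ denotes the topologically nilpotent elements. Moreover, $|D_G(\gamma)|=|D_{\g_{rs}}(X)|$. Hence the orbital integrals of functions on such a subset are exactly those of functions on $\g_{rs}(F)^{\mathrm{tn}}$. For cuspidal functions, only the subsets with $s^N=1$ contribute. Finally, the elements $X$ that are regular in $\g_r$ are dense, so they determine the orbital integrals.
\end{proof}

\subsection{The isometry}

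\begin{theorem}\label{thm:ell}
There is a unique isomorphism $\sS:\Ell(G)\to\Ell(G^\vee)$ such that
\[
(\sS\Theta)_{r^\vee}(a,\kappa,s)=\Theta_r(a,s,\kappa).
\]
It has the following properties.
\begin{enumerate}
\item It is an isometry for the elliptic inner products.
\item $\Theta$ is constant on stable conjugacy classes, across all pure inner forms, if and only if $\sS\Theta$ vanishes at every element with nontrivial $N$-primary torsion part.
\item It identifies the subspaces spanned by characters of depth zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Elements of $\cI^{\mathrm{ell}}(G_r)$ are balanced, since they vanish when $T_a$ has a nontrivial split subtorus. By Theorem \ref{thm:zero}, $\sS$ identifies $\cI^{\mathrm{ell}}(G_r)$ with $\cI^{\mathrm{ell}}(G^\vee_{r^\vee})$. Lemma \ref{lem:descent} now gives the isomorphism.

\smallskip
(1) On each pure inner form, the elliptic norm is
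\[
\|\Theta\|^2=\sum_T\frac1{|W(G(F),T(F))|\,\vol T(F)}\int_{T(F)}|D_G|\,|\Theta|^2,
\]
where $T$ runs over the conjugacy classes of anisotropic maximal tori. By \eqref{eq:theta} and the Plancherel formula on $H^1(F,T_a)$, the sum over all pure inner forms is
\[
\sum_r\int\frac{\vol T_a(F)}{|H^1(F,T_a)|}\sum_{s,\kappa}|\Theta_r(a,s,\kappa)|^2\,da .
\]
Here $da$ is locally the measure given by $B$ on the Lie algebra of $T_a$. It is the same for both groups.

It remains to see that the ratio in the integrand is the same for $T_a$ and $T_a^\vee$. Let $C$ be the kernel of the isogeny $T_a\to T_a^\vee$ defined by $B$. This isogeny locally preserves the measures. Since $T_a$ is anisotropic, $H^2(F,T_a)=0$, and we have an exact sequence
\[
0\to C(F)\to T_a(F)\to T_a^\vee(F)\to H^1(C)\to H^1(T_a)\to H^1(T_a^\vee)\to H^2(C)\to0 .
\]
The order of $C$ is prime to $p$, so Tate's Euler characteristic formula gives $|C(F)|\,|H^2(C)|=|H^1(C)|$. Hence
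\[
\frac{\vol T_a^\vee(F)}{\vol T_a(F)}=\frac{|H^1(F,T_a^\vee)|}{|H^1(F,T_a)|}.
\]

\smallskip
(2) Both conditions say that $\Theta_r(a,s,\kappa)=0$ whenever $\kappa\ne1$.

\smallskip
(3) Call $\Theta$ \emph{homogeneous} if each $\Theta_r$, on the topologically nilpotent set, is a finite sum of eigenfunctions of the dilation $a\mapsto t^2a$. This property is preserved by $\sS$. So it suffices to show that it characterizes the span of the characters of depth zero.

We work on one pure inner form, with group of points $G(F)$. Let $\mathcal D$ be the span of the characteristic functions of the cosets $\gamma G(F)_{x,0+}$, where $x$ is a point of the building fixed by $\gamma$. Write $\gamma=h\exp X$, with $h$ of finite order prime to $p$. Then $x$ lies in the building of $G_h^\circ$ \cite{PY}. Since $G(F)_{x,0+}$ is a pro-$p$ group, conjugation identifies the coset with
\[
G(F)_{x,0+}\times^{G_h^\circ(F)_{x,0+}}h\exp\big(X+\g_h(F)_{x,0+}\big).
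\]
So, under descent, the orbital integrals of $\mathcal D$ correspond to those of the functions $1_{X+\g_h(F)_{x,0+}}$, with $X\in\g_h(F)_{x,0}$ topologically nilpotent.

By DeBacker \cite[Theorem 2.1.5]{DB}, the Shalika germ expansion of these functions holds on the whole topologically nilpotent set, and the nilpotent orbital integrals are linearly independent on their span. Shalika germs are eigenfunctions of the dilation. A finite sum of eigenfunctions is determined by its germ at $0$. Therefore $\Theta$ is homogeneous if and only if it is the orbital integral of a cuspidal function in $\mathcal D$.

An irreducible representation of depth zero has a pseudo-coefficient in $\mathcal D$, namely its Euler--Poincar\'e function \cite{SS,MSo}. So its character is homogeneous.

Conversely, suppose that $\Theta$ comes from a cuspidal $f\in\mathcal D$. A representation of positive depth has no vector fixed by any $G(F)_{x,0+}$, so $f$ acts on it by zero. By the Weyl integration formula, $\Theta$ is orthogonal to all characters of positive depth. In particular, this applies to the characters of depth zero. Thus $\Ell(G)$ is the orthogonal sum of the span of the characters of depth zero and the span of those of positive depth, and $\Theta$ lies in the first summand.
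\end{proof}

\begin{example}
For $\mathrm{SL}_2(F)$, the depth zero part of $\Ell$ has dimension $q+7$. It has a basis given by $q+3$ supercuspidal representations, the Steinberg representation, and one constituent from each of the three reducible unitary principal series. For $\mathrm{PGL}_2$, each of the two pure inner forms has $(q-1)/2+4$ discrete series representations of depth zero, and these give a basis. The total is again $q+7$.
\end{example}

\end{document}
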